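\documentclass{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\pw}{pw}

\begin{document}

\title{Approximating rank-width and branch-width\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that finds a decomposition
of width at most $10k^{2}$ for any graph of rank-width $k$. The running time
does not depend on $k$. The algorithm also applies to the branch-width of
matroids and of arbitrary connectivity functions. More generally, for every
$w\geq35k$ a decomposition of width at most $w$ can be found in time
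$2^{O(k^{2}/w)}$ times a polynomial. We prove that this exponent is optimal up
to a constant factor, even for randomized algorithms on matroids given by rank
oracles.

\bigskip

Mathematics Subject Classification. 05B35, 05C85, 68W25
\end{abstract}

\section{Introduction}

Let $G$ be a looped simple graph, with adjacency matrix $A(G)$ over $GF(2)$.
The \emph{cut-rank} $\rho_{G}(X)$ of a set $X\subseteq V(G)$ is the rank of
the submatrix of $A(G)$ with rows in $X$ and columns in $V(G)-X$. Cut-rank is
invariant under local complementation. It measures connectivity in Bouchet's
isotropic systems \cite{Bi, Bc}, and also in the \emph{isotropic matroid}
$M[IAS(G)]$, which Traldi \cite{T} showed to be a complete invariant of $G$ up
to isomorphism, local complementation and loop complementation.

Cut-rank is an example of a \emph{connectivity function}: an integer-valued
function $\lambda$ on the subsets of a finite set $V$, such that
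$\lambda(\varnothing)=0$ and
\[
\lambda(X)=\lambda(V-X),\qquad
\lambda(X\cap Y)+\lambda(X\cup Y)\leq\lambda(X)+\lambda(Y)
\]
for all $X,Y\subseteq V$. We write $n=|V|$, and assume that $n\geq2$. A
\emph{decomposition} of $V$ is a tree whose leaves are the elements of $V$ and
whose other nodes have degree three. Deleting an edge divides the leaves into
two sets, which are \emph{displayed} by that edge. The \emph{width} of the
decomposition is the largest value of $\lambda$ on a displayed set, and the
\emph{branch-width} $\bw(\lambda)$ is the least width of a decomposition
\cite{RS}. The \emph{rank-width} of $G$ is $\bw(\rho_{G})$ \cite{OS}. The
branch-width of a matroid $M$ on $V$ with rank function $r$ is the
branch-width of
\[
\lambda_{M}(X)=r(X)+r(V-X)-r(V).
\]
(Many authors add $1$ to this last number.)

Decompositions of small width are the starting point of many algorithms,
including Courcelle's algorithm for interlace polynomials \cite{C}, and much
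work has gone into finding them. Oum and Seymour \cite{OS} showed that if $G$
has rank-width $k$ then a decomposition of width at most $3k+1$ can be found
in time $8^{k}n^{O(1)}$. The dependence on $n$ was improved by Oum \cite{Oq},
Fomin and Korhonen \cite{FK}, and Korhonen and Soko{\l}owski \cite{KS}. Exact
fixed-parameter algorithms were given for rank-width and for matroids
represented over a fixed finite field by Hlin\v{e}n\'{y} and Oum \cite{HO},
and for arbitrary connectivity functions by Korhonen and Oum \cite{KO}.

All of these algorithms take time at least exponential in $k$. For tree-width,
Feige, Hajiaghayi and Lee \cite{FHL} obtain width $O(k\sqrt{\log k})$ in
polynomial time. For rank-width we know of no earlier polynomial-time
algorithm whose output has width bounded by a polynomial in $k$. One can run
the algorithm of \cite{OS} when $k=O(\log n)$, and use an arbitrary
decomposition otherwise, but the resulting bound is exponential in $k$. In the
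other direction, Yamazaki \cite{Y} showed that approximation within a constant
factor is hard under the small set expansion hypothesis.

Our first result is a polynomial bound in polynomial time.

\begin{theorem}
\label{graphs}There is a deterministic polynomial-time algorithm which, given
a graph $G$, finds a decomposition of $\rho_{G}$ of width at most $10k^{2}$,
where $k$ is the rank-width of $G$.
\end{theorem}

The algorithm uses no special property of graphs. In the next two theorems
$\lambda$ is given by an oracle, and each oracle call or arithmetic operation
counts as one step. Logarithms written $\log$ have base $2$.

\begin{theorem}
\label{poly}There is a deterministic algorithm which, given a connectivity
function $\lambda$, takes $n^{O(1)}$ steps and finds a decomposition of width
at most
\[
\min\left\{10k^{2},\ 35\max\{k,\,k^{2}/\log n\}\right\},
\qquad\text{where }k=\bw(\lambda).
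\]
\end{theorem}

More time yields smaller width, and a constant ratio when the time is
exponential in $k$:

\begin{theorem}
\label{trade}There is a deterministic algorithm which, given a connectivity
function $\lambda$ and integers $1\leq t\leq k$, takes $2^{t}(n+k)^{O(1)}$
steps and does one of the following.

\begin{enumerate}
\item It finds a decomposition of width less than $35k^{2}/t$.

\item It correctly reports that $\bw(\lambda)>k$.
\end{enumerate}
\end{theorem}

One may ask whether the square in these bounds is necessary. In the oracle
model it is, and so is the whole tradeoff.

\begin{theorem}
\label{lower}Let $k,w,n$ be integers with $1\leq k\leq w$ and $n\geq3w+2$.
Suppose a randomized algorithm makes at most $q$ queries to the rank oracle of
an $n$-element matroid. Suppose it accepts with probability at least $2/3$
when the branch-width is at most $k$, and with probability at most $1/3$ when
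the branch-width is greater than $w$. Then
\[
q\geq\frac{1}{6}\exp\left(\frac{k^{2}}{5w}\right).
\]
\end{theorem}

If $w\geq35k$ we may take $t=\lceil35k^{2}/w\rceil$ in Theorem \ref{trade}. Up
to polynomial factors, then, the cost of distinguishing branch-width at most
$k$ from branch-width greater than $w$ is $2^{\Theta(k^{2}/w)}$. In particular
every constant-factor approximation needs $2^{\Omega(k)}$ queries, and the
bound of \cite{FHL} has no analogue for matroids given by oracles. Theorem
\ref{lower} does not apply to algorithms that read the adjacency matrix of a
graph, and we do not know whether the exponent $2$ of Theorem \ref{graphs} can
be reduced.

The algorithms combine two earlier ideas. The first is the recursive splitting
used by Oum and Seymour \cite{OS}, in which one chooses a set of terminals and
looks for a cut whose value is less than the number of terminals on either
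side. They try every bipartition of the terminals, and this is the source of
their factor $8^{k}$. The second is due to Svitkina and Fleischer \cite{SF},
who approximate sparsest cuts of submodular functions by choosing random signs
and minimizing a single submodular function. On $N$ terminals this method
loses a factor of about $\sqrt{N}$. The splitting step can afford that loss as
soon as $N$ is of order $k^{2}$. We replace the random signs with explicit
families, which we call detectors.

Section 2 contains background. The splitting step is discussed in Section 3,
and detectors are constructed in Section 4, where Theorems \ref{graphs} --
\ref{trade} are proved. In Section 5 we prove Theorem \ref{lower}, using
lattice path matroids. The last section gives consequences for vertex-minors,
linear rank-width, the trellis complexity of codes, and clique-width.

\section{Connectivity functions}

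Let $\lambda$ be a connectivity function on $V$. Submodularity for $X$ and
$V-X$ shows that $\lambda(X)\geq0$. It follows that both $\lambda(X\cap Y)$
and $\lambda(X\cup Y)$ are at most $\lambda(X)+\lambda(Y)$. Every
decomposition displays every singleton, so $\lambda(\{v\})\leq\bw(\lambda)$
for each $v\in V$. Hence
\begin{equation}
\lambda(X)\leq n\bw(\lambda)\quad\text{for every }X\subseteq V.
\label{trivial}
\end{equation}

Here is the relation between our two main examples; see also \cite{TB}. The
matroid $M=M[IAS(G)]$ is represented by $(I\mid A(G)\mid I+A(G))$, so each
vertex corresponds to a triple of columns. Let $\tau(X)$ be the union of the
triples of the vertices in $X$. The columns of $\tau(X)$ in $I$ span the
vectors supported on $X$, and modulo these vectors the remaining columns of
$\tau(X)$ have rank $\rho_{G}(X)$. Thus $r(\tau(X))=|X|+\rho_{G}(X)$, and
\[
\lambda_{M}(\tau(X))=2\rho_{G}(X).
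\]
In particular $\rho_{G}$ is a connectivity function.

The only algorithmic result needed for Theorems \ref{graphs} -- \ref{trade} is
the following, due to Iwata, Fleischer and Fujishige \cite{IFF} and Schrijver
\cite{S}.

\begin{theorem}
\label{sfm}Given an oracle for a submodular function on the subsets of an
$n$-element set, one can find a minimizing subset deterministically, using
$n^{O(1)}$ oracle calls and arithmetic operations.
\end{theorem}

We also use a standard fact about trees. If $\Omega$ is a set of size $N$, we
say $S\subseteq\Omega$ is \emph{balanced} if $N/3\leq|S|\leq2N/3$. Notice that
then
\begin{equation}
|S|\,(N-|S|)\geq2N^{2}/9. \label{product}
\end{equation}

\begin{lemma}
\label{balanced}Let $|\Omega|=N$, and let $\mu:\Omega\rightarrow V$ be a
function with $|\mu^{-1}(v)|\leq2N/3$ for every $v\in V$. Then there is a set
$Y\subseteq V$ such that $\lambda(Y)\leq\bw(\lambda)$ and $\mu^{-1}(Y)$ is
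balanced.
\end{lemma}

\begin{proof}
Take a decomposition of least width, and suppose no displayed set has a
balanced preimage. Direct each edge toward the side whose preimage has more
than $2N/3$ elements. Some node has no outgoing edge. By hypothesis this node
is not a leaf. Its three branches therefore partition $\Omega$ into three sets
of size less than $N/3$, which is impossible.
\end{proof}

\section{Markings and splits}

To \emph{split} a set is to partition it into two nonempty parts. Suppose we
split $V$, and go on splitting the parts until all of them are singletons. The
$n-1$ splits form a rooted binary tree, and suppressing the root yields a
decomposition. Its displayed sets are the parts created along the way,
together with their complements. So our task is to keep $\lambda$ small on
every part.

\subsection{Markings}

The following notion takes the place of a set of terminals. Repetitions are
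allowed, so we need not assume that $\lambda$ is at most $1$ on singletons.

\begin{definition}
Let $X\subseteq V$, and let $\Omega$ be a finite set. A \emph{marking for} $X$
is a function $\mu:\Omega\rightarrow V-X$ such that
$|\mu^{-1}(Z)|\leq\lambda(Z)$ for every $Z\subseteq V-X$.
\end{definition}

\begin{lemma}
\label{mark}If $|\Omega|\leq\lambda(X)$ then a marking
$\mu:\Omega\rightarrow V-X$ exists, and can be found in $(n+|\Omega|)^{O(1)}$
steps.
\end{lemma}

\begin{proof}
We use Edmonds' greedy construction \cite{E}. Let
$U=V-X=\{u_{1},\ldots,u_{m}\}$, and for $Z\subseteq U$ let
\[
g(Z)=\min\{\lambda(Z^{\prime})\mid Z\subseteq Z^{\prime}\subseteq U\}.
\]
Then $g$ is nondecreasing, $g\leq\lambda$, $g(\varnothing)=0$ and
$g(U)=\lambda(X)$. If $Z_{1}^{\prime}$ and $Z_{2}^{\prime}$ attain the minima
for $Z_{1}$ and $Z_{2}$, then their intersection and union are candidates for
$Z_{1}\cap Z_{2}$ and $Z_{1}\cup Z_{2}$. Hence $g$ is submodular.

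Let $U_{i}=\{u_{1},\ldots,u_{i}\}$ and $y_{i}=g(U_{i})-g(U_{i-1})$. The
$y_{i}$ are nonnegative integers with sum $\lambda(X)$, and Theorem \ref{sfm}
computes them. For $Z\subseteq U$, submodularity gives
\[
\sum_{u_{i}\in Z}y_{i}\leq
\sum_{u_{i}\in Z}\bigl(g(Z\cap U_{i})-g(Z\cap U_{i-1})\bigr)
=g(Z)\leq\lambda(Z).
\]
As $|\Omega|\leq\sum y_{i}$, we may choose $\mu$ so that
$|\mu^{-1}(u_{i})|\leq y_{i}$ for every $i$. This $\mu$ is a marking.
\end{proof}

The next lemma is the uncrossing argument of \cite{OS}.

\begin{lemma}
\label{split}Let $\mu$ be a marking for $X$, and suppose $Y\subseteq V$
satisfies
\[
\lambda(Y)<\min\{|\mu^{-1}(Y)|,\,|\mu^{-1}(V-Y)|\}.
\]
Then $X\cap Y$ and $X-Y$ are nonempty, and $\lambda$ is less than $\lambda(X)$
on each of them.
\end{lemma}

\begin{proof}
The complement of $X\cup Y$ is a subset of $V-X$, and its preimage is
$\mu^{-1}(V-Y)$. Therefore
$\lambda(X\cup Y)\geq|\mu^{-1}(V-Y)|>\lambda(Y)$, and
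\[
\lambda(X\cap Y)\leq\lambda(X)+\lambda(Y)-\lambda(X\cup Y)<\lambda(X).
\]
Replacing $Y$ with $V-Y$ gives $\lambda(X-Y)<\lambda(X)$. In particular
neither part equals $X$, so neither part is empty.
\end{proof}

\subsection{Finding splits}

If $d$ is a real-valued function on $\Omega$ and $S\subseteq\Omega$, then
$d(S)$ denotes the sum of the values of $d$ on $S$.

\begin{definition}
Let $\Omega$ be a set of even size $N\geq2$, and let $k\geq1$ be an integer.
An $(N,k)$\emph{-detector} is a family $\mathcal{D}$ of functions
$d:\Omega\rightarrow\{1,-1\}$ with these two properties.

\begin{enumerate}
\item Every $d\in\mathcal{D}$ has $d(\Omega)=0$.

\item For every balanced $S\subseteq\Omega$, some $d\in\mathcal{D}$ has
$|d(S)|>k$.
\end{enumerate}
\end{definition}

Observe that the definition does not mention $\lambda$. Also, property 2 for a
set of size $N/2$ implies that $N>2k$.

\begin{lemma}
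\label{negative}Let $\mathcal{D}$ be an $(N,k)$-detector on $\Omega$, and let
$\mu:\Omega\rightarrow V$ have $|\mu^{-1}(v)|\leq k$ for every $v\in V$. If
$\bw(\lambda)\leq k$ then there are $d\in\mathcal{D}$ and $Y\subseteq V$ with
$\lambda(Y)<d(\mu^{-1}(Y))$.
\end{lemma}

\begin{proof}
As $k<N/2$, Lemma \ref{balanced} provides a set $Y$ such that
$\lambda(Y)\leq k$ and $\mu^{-1}(Y)$ is balanced. Choose $d\in\mathcal{D}$
with $|d(\mu^{-1}(Y))|>k$. Complementing $Y$ preserves $\lambda(Y)$ and
changes the sign of $d(\mu^{-1}(Y))$, so one of $Y$, $V-Y$ satisfies the
lemma.
\end{proof}

\begin{proposition}
\label{engine}Given $\lambda$ and an $(N,k)$-detector $\mathcal{D}$, one can
either find a decomposition of width less than $N+k$ or correctly report that
$\bw(\lambda)>k$, deterministically and in $|\mathcal{D}|(n+N)^{O(1)}$ steps.
\end{proposition}

\begin{proof}
If some $v\in V$ has $\lambda(\{v\})>k$, report that $\bw(\lambda)>k$.
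Otherwise split $V$ recursively, maintaining $\lambda(X)<N+k$ for every part
$X$. This holds at the start because $\lambda(V)=0$. Let $X$ be a part with at
least two elements.

Case 1: $\lambda(X)<N$. Choose any $v\in X$, and split $X$ into $\{v\}$ and
$X-\{v\}$. We have $\lambda(\{v\})\leq k$ and
\[
\lambda(X-\{v\})\leq\lambda(X)+\lambda(V-\{v\})<N+k.
\]

Case 2: $\lambda(X)\geq N$. Use Lemma \ref{mark} to find a marking
$\mu:\Omega\rightarrow V-X$. For each $d\in\mathcal{D}$, the function
\[
f_{d}(Y)=\lambda(Y)-d(\mu^{-1}(Y))
\]
is submodular, because the subtracted term is additive in $Y$. Minimize each
$f_{d}$ using Theorem \ref{sfm}.

If no minimum is negative, report that $\bw(\lambda)>k$. This is correct by
Lemma \ref{negative}, since $|\mu^{-1}(v)|\leq\lambda(\{v\})\leq k$ for every
$v$.

Otherwise we have found $d$ and $Y$ with $f_{d}(Y)<0$. As $d(\Omega)=0$,
\[
\lambda(Y)<d(\mu^{-1}(Y))=-d(\mu^{-1}(V-Y))
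\leq\min\{|\mu^{-1}(Y)|,\,|\mu^{-1}(V-Y)|\}.
\]
Lemma \ref{split} then allows us to split $X$ into $X\cap Y$ and $X-Y$.

There are at most $n-1$ splits, and each takes $|\mathcal{D}|(n+N)^{O(1)}$
steps.
\end{proof}

Notice that the set $Y$ found in Case 2 need not resemble any set displayed by
an optimal decomposition, and $\lambda(Y)$ may be much larger than $k$. The
optimal decomposition is used only to show that a negative minimum exists.

\section{Detectors}

We give two constructions. The first has polynomial size. The second uses more
functions in order to reduce $N$.

\subsection{Hadamard matrices}

\begin{proposition}
\label{hadamard}Let $k\geq1$, let $N=2^{s}$ be the least power of $2$ with
$N\geq9k^{2}/2$, and let $\Omega=GF(2)^{s}$. Then the $N-1$ functions
\[
d_{a}(x)=(-1)^{a\cdot x},\qquad0\neq a\in\Omega,
\]
form an $(N,k)$-detector, and $N+k<10k^{2}$.
\end{proposition}

\begin{proof}
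Together with the constant function $1$, these functions form an orthogonal
basis of $\mathbb{R}^{\Omega}$ in which every member has squared length $N$.
In particular $d_{a}(\Omega)=0$. If $S$ is balanced, Parseval's identity for
the indicator function of $S$ and inequality (\ref{product}) give
\[
\sum_{a\neq0}d_{a}(S)^{2}=N|S|-|S|^{2}\geq2N^{2}/9\geq Nk^{2}.
\]
The sum has $N-1$ terms, so one of them exceeds $k^{2}$. Finally $N<9k^{2}$ by
the choice of $N$.
\end{proof}

\subsection{Independent signs on blocks}

The idea of the second construction is to divide $\Omega$ into $t$ blocks.
Each block contributes about $\sqrt{N/t}$ to $d(S)$, and by trying all $2^{t}$
signs of the blocks we make these contributions add up to about $\sqrt{Nt}$.
Within a block we use the fourth moment method of Berger \cite{Be}.

\begin{lemma}
\label{moment}For every integer $b\geq4$ one can construct, in $b^{O(1)}$
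steps, a list $\mathcal{E}$ of fewer than $16b^{4}$ vectors in $\{1,-1\}^{b}$
with the following property. If $a\in\{0,1,-1\}^{b}$ has $m$ nonzero entries,
then the average of $|\varepsilon\cdot a|$ over $\varepsilon\in\mathcal{E}$ is
at least $m/\sqrt{3b}$.
\end{lemma}

\begin{proof}
Let $F$ be a field of characteristic $2$ with $b\leq|F|<2b$. Choose distinct
$\alpha_{1},\ldots,\alpha_{b}\in F$ and a nonzero $GF(2)$-linear map
$\ell:F\rightarrow GF(2)$. For each polynomial $f$ over $F$ of degree at most
$3$, put the vector with entries $\varepsilon_{j}=(-1)^{\ell(f(\alpha_{j}))}$
in the list. By interpolation, any four entries of a random member of the list
are independent uniform signs.

We may assume $m>0$. The random variable $Z=\varepsilon\cdot a$ has
$\mathbb{E}Z^{2}=m$ and $\mathbb{E}Z^{4}=3m^{2}-2m\leq3m^{2}$. H\"{o}lder's
inequality gives
$\mathbb{E}Z^{2}\leq(\mathbb{E}|Z|)^{2/3}(\mathbb{E}Z^{4})^{1/3}$, so
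$\mathbb{E}|Z|\geq\sqrt{m/3}$. As $m\leq b$, this is at least $m/\sqrt{3b}$.
\end{proof}

\begin{proposition}
\label{blocks}For integers $1\leq t\leq k$ one can construct, in
$2^{t}k^{O(1)}$ steps, an $(N,k)$-detector with $N+k\leq35k^{2}/t$.
\end{proposition}

\begin{proof}
Let $b=\lceil16k^{2}/t^{2}\rceil$ and $N=2tb$. As $t\leq k\leq k^{2}/t$,
\[
N+k\leq32k^{2}/t+2t+k\leq35k^{2}/t.
\]
Let $\Omega=\mathbb{Z}_{N-1}\cup\{\infty\}$. The two-element subsets of
$\Omega$ are partitioned into $N-1$ perfect matchings: for
$c\in\mathbb{Z}_{N-1}$, match $c$ with $\infty$, and match $c+x$ with $c-x$
for $x\neq0$. Each matching has $tb$ pairs, which we list in any way as
$(p_{ij},q_{ij})$ with $1\leq i\leq t$ and $1\leq j\leq b$.

For each of these matchings, each $\varepsilon$ in the list $\mathcal{E}$ of
Lemma \ref{moment}, and each $\sigma\in\{1,-1\}^{t}$, put in $\mathcal{D}$ the
function
\[
d(p_{ij})=\sigma_{i}\varepsilon_{j},\qquad
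d(q_{ij})=-\sigma_{i}\varepsilon_{j}.
\]
Every such function has $d(\Omega)=0$, and the construction takes
$2^{t}k^{O(1)}$ steps.

Let $S$ be balanced. By (\ref{product}), at least $2N^{2}/9$ two-element
subsets of $\Omega$ have exactly one element in $S$. Hence some matching
contains at least $2N/9=4tb/9$ of them. For this matching let
$a_{ij}=1_{S}(p_{ij})-1_{S}(q_{ij})$, and let $a_{i}=(a_{i1},\ldots,a_{ib})$.
The vectors $a_{1},\ldots,a_{t}$ have at least $4tb/9$ nonzero entries in all.
Summing the averages of Lemma \ref{moment}, we see that some
$\varepsilon\in\mathcal{E}$ has
\[
\sum_{i=1}^{t}|\varepsilon\cdot a_{i}|\geq\frac{4tb}{9\sqrt{3b}}
=\frac{4t\sqrt{b}}{9\sqrt{3}}\geq\frac{16k}{9\sqrt{3}}>k.
\]
Choose $\sigma$ so that $\sigma_{i}(\varepsilon\cdot a_{i})\geq0$ for every
$i$. The corresponding function has
$d(S)=\sum_{i}|\varepsilon\cdot a_{i}|>k$.
\end{proof}

\subsection{Theorems \ref{graphs} -- \ref{trade}}

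Theorem \ref{trade} follows at once from Propositions \ref{engine} and
\ref{blocks}.

To prove Theorem \ref{poly}, apply Proposition \ref{engine} twice for each
trial value $j\in\{1,\ldots,n^{2}\}$ of the branch-width. Use the detector of
Proposition \ref{hadamard} the first time, and the detector of Proposition
\ref{blocks} with $t=\min\{j,\lceil\log n\rceil\}$ the second time. As
$2^{t}\leq2n$, all of this takes $n^{O(1)}$ steps. Add one arbitrary
decomposition to those that are found, and return one of least width.

Let $k=\bw(\lambda)$. If $1\leq k\leq n^{2}$ then both applications with $j=k$
produce decompositions, and these satisfy the two bounds of the theorem. If
$k=0$ then (\ref{trivial}) shows that every decomposition has width $0$. If
$k>n^{2}$ then (\ref{trivial}) shows that every decomposition has width at
most $nk<k^{2}/n$, which satisfies both bounds. This proves Theorem
\ref{poly}.

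Theorem \ref{graphs} follows, because $\rho_{G}$ is computed by Gaussian
elimination. The same reasoning applies to any matroid whose rank function can
be computed in polynomial time. For graphs and matroids no width exceeds $n$,
so the smaller of $n$ and the bound of Theorem \ref{poly} also gives an
approximation ratio of $O(\sqrt{n/\log n})$.

\section{A lower bound for matroids}

We prove Theorem \ref{lower} by hiding a matroid of small branch-width so that
almost every query receives the answer it would receive from a uniform
matroid. This kind of argument was used for other submodular problems in
\cite{GHIM, SF}, where one set is hidden. Here a whole decomposition must be
hidden, and we use a random ordering of the ground set.

\subsection{Walks in a strip}

Let $E$ be a set with $2m$ elements, and let $\pi=(e_{1},\ldots,e_{2m})$ be an
ordering of $E$. Write $P_{i}=\{e_{1},\ldots,e_{i}\}$. An $m$-element set
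$B\subseteq E$ determines a walk with heights
\[
h_{i}=2|B\cap P_{i}|-i,\qquad0\leq i\leq2m.
\]
The walk starts and ends at $0$, and steps up precisely at the elements of
$B$. Fix an integer $k\geq1$, and say $B$ is $\pi$\emph{-central} if
$|h_{i}|\leq k$ for every $i$.

The next lemma describes one of the lattice path matroids of Bonin, de Mier
and Noy \cite{BMN}.

\begin{lemma}
\label{strip}The $\pi$-central sets are the bases of a matroid $L_{\pi}$ on
$E$. It has $\lambda_{L_{\pi}}(P_{i})\leq k$ for every $i$, and its
branch-width is at most $k$.
\end{lemma}

\begin{proof}
Identify $e_{i}$ with $i$, and let $b_{1}<\cdots<b_{m}$ be the elements of
$B$. The height just after the $j$th upward step is $2j-b_{j}$, and the height
just before it is $2j-1-b_{j}$. So $B$ is central if and only if
$b_{j}\in I_{j}$ for every $j$, where
\[
I_{j}=\{i\in E\mid2j-k\leq i\leq2j-1+k\}.
\]
Both endpoints of $I_{j}$ are nondecreasing in $j$. It follows that a system
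of distinct representatives of $I_{1},\ldots,I_{m}$ remains one when it is
sorted into increasing order. Thus the central sets are exactly the
transversals of $I_{1},\ldots,I_{m}$. There is at least one, namely
$\{2,4,\ldots,2m\}$, so they are the bases of a transversal matroid of rank
$m$.

Every basis meets $P_{i}$ in at least $(i-k)/2$ and at most $(i+k)/2$
elements. Hence $r(P_{i})\leq(i+k)/2$ and $r(E-P_{i})\leq m-(i-k)/2$, so
$\lambda_{L_{\pi}}(P_{i})\leq k$. Splitting off $e_{2m},e_{2m-1},\ldots$ in
turn gives a decomposition of width at most $k$, because the connectivity
function of a matroid is at most $1$ on singletons.
\end{proof}

\begin{lemma}
\label{reflect}Let $B$ be a fixed $m$-element subset of $E$, and choose $\pi$
uniformly at random. Then the probability that $B$ is not $\pi$-central is at
most $2\exp(-k^{2}/(2m))$.
\end{lemma}

\begin{proof}
The walk of $B$ is uniformly distributed among the $\binom{2m}{m}$ walks of
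length $2m$ from $0$ to $0$. Let $a=k+1$. If $a>m$, no such walk reaches
height $a$. Otherwise, reflecting the part of a walk after its first visit to
$a$ shows that $\binom{2m}{m+a}$ of the walks reach $a$. Their proportion is
\[
\prod_{j=1}^{a}\frac{m-a+j}{m+j}\leq\left(1-\frac{a}{2m}\right)^{a}
\leq\exp\left(-\frac{k^{2}}{2m}\right).
\]
The same bound holds for the walks that reach $-a$.
\end{proof}

\subsection{Theorem \ref{lower}}

Let $2m$ be the even member of $\{3w+1,3w+2\}$, so that $2m\leq5w$. Fix a
$2m$-element subset $E$ of the ground set. In all the matroids considered
below, the other $n-2m$ elements are loops. Adjoining loops does not change
branch-width.

Let $U$ be the uniform matroid of rank $m$ on $E$. Then
$\lambda_{U}(X)=\min\{|X\cap E|,|E-X|\}$. Lemma \ref{balanced}, with $\mu$ the
inclusion of $E$, shows that $U$ has branch-width at least $2m/3>w$. Therefore
the algorithm accepts $U$ with probability at most $1/3$. By Lemma
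\ref{strip}, it accepts every $L_{\pi}$ with probability at least $2/3$.

Fix the random choices of the algorithm, and run it on $U$. For each set $X$
that it queries, choose an $m$-element set $B_{X}\subseteq E$ that either
contains $X\cap E$ or is contained in $X\cap E$. These sets do not depend on
$\pi$. If $B_{X}$ is a basis of $L_{\pi}$, then the rank of $X$ in $L_{\pi}$
is $\min\{|X\cap E|,m\}$, just as in $U$. Consequently, if every $B_{X}$ is
$\pi$-central then the algorithm makes the same queries on $L_{\pi}$, receives
the same answers, and reaches the same decision.

Now choose $\pi$ at random. By Lemma \ref{reflect}, the two decisions differ
with probability at most $2q\exp(-k^{2}/(2m))$. Averaging over the random
choices of the algorithm, we conclude that
\[
\frac{1}{3}\leq2q\exp\left(-\frac{k^{2}}{2m}\right)
\leq2q\exp\left(-\frac{k^{2}}{5w}\right).
\]
This proves Theorem \ref{lower}.

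To compare this with Theorem \ref{poly}, let $0<\delta<1$, let $k$ be large,
and take $w=\lfloor\delta k^{2}/\ln k\rfloor$ and $n=3w+2$. Then
$k\leq n\leq k^{2}$, and Theorem \ref{lower} requires at least
$n^{1/(10\delta)}/6$ queries. As $\delta$ is arbitrary, no oracle algorithm
with polynomially many queries improves the bound $O(k+k^{2}/\log n)$ by more
than a constant factor in this range.

\section{Some consequences}

\subsection{Vertex-minors}

A \emph{vertex-minor} of a simple graph $G$ is an induced subgraph of a graph
obtained from $G$ by local complementations. When the algorithm of Proposition
\ref{engine} reports that a graph has large rank-width, its reason can be
stated in terms of a short list of vertex-minors. We use Oum's analogue of
Tutte's linking theorem \cite{Ov}: if $A$ and $B$ are disjoint subsets of
$V(G)$, then $G$ has a vertex-minor $H$ with $V(H)=A\cup B$ and
\[
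\rho_{H}(A)=\min\{\rho_{G}(Y)\mid A\subseteq Y\subseteq V(G)-B\}.
\]

\begin{corollary}
Let $G$ be a simple graph, and let $k$ and $s$ be as in Proposition
\ref{hadamard}. Then each of the following conditions implies the next.

\begin{enumerate}
\item The rank-width of $G$ is at least $10k^{2}$.

\item Some set $W\subseteq V(G)$ can be identified with $GF(2)^{s}$ so that
for every linear hyperplane $A\subset W$, $G$ has a vertex-minor $H$ with
$V(H)=W$ and $\rho_{H}(A)=|A|$.

\item The rank-width of $G$ is greater than $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose condition 1 holds, and run the algorithm of Proposition \ref{engine}
with the detector of Proposition \ref{hadamard}. It cannot produce a
decomposition. As $\rho_{G}$ is at most $1$ on singletons, it stops in Case 2,
with an injective marking $\mu$ for which every $f_{d}$ is nonnegative.
Identify $\Omega$ with its image $W$. If $A$ is the hyperplane on which
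$d_{a}=1$, then every $Y$ with $Y\cap W=A$ has
$\rho_{G}(Y)\geq d_{a}(A)=|A|$. Oum's theorem, with $B=W-A$, gives condition
2.

Suppose condition 2 holds, and let $A$ and $H$ correspond to $d_{a}$. The
submatrix of $A(H)$ with rows $A$ and columns $B=W-A$ is nonsingular. For
$Y\subseteq V(G)$, keep its rows in $A\cap Y$ and delete its columns in
$B\cap Y$. The result has rank at least $|A\cap Y|-|B\cap Y|$, so
\[
\rho_{G}(Y)\geq\rho_{H}(Y\cap W)\geq d_{a}(Y\cap W).
\]
This holds for all $a$ and $Y$, so Lemma \ref{negative} gives condition 3.
\end{proof}

\subsection{Linear orderings}

The \emph{width} of an ordering of $V$ is the largest value of $\lambda$ on an
initial segment, and the least width of an ordering is the \emph{path-width}
$\pw(\lambda)$. For cut-rank this is \emph{linear rank-width}. For the matroid
of a linear code it is the \emph{trellis-width} of the code, which is NP-hard
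to compute \cite{K}.

\begin{corollary}
\label{path}Given a connectivity function with path-width $p$, one can find an
ordering of width $O(p^{2}+p\log n)$ deterministically in $n^{O(1)}$ steps.
\end{corollary}

\begin{proof}
Every singleton is the difference of two initial segments of an optimal
ordering, so $\lambda$ is at most $2p$ on singletons. Splitting off the
elements in that order shows that $\bw(\lambda)\leq2p$. Theorem \ref{poly}
therefore provides a sequence of splits in which every part has
$\lambda=O(p+p^{2}/\log n)$.

Order $V$ recursively, placing the larger part of each split first and
breaking ties arbitrarily. Follow the splits from $V$ down to an element $v$.
The set of elements preceding $v$ is the union of the first parts of those
splits at which $v$ lies in the second part. Each such split at least halves
the part containing $v$, so there are at most $\log n$ of them. The bound
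follows by subadditivity.
\end{proof}

The matroids $L_{\pi}$ have path-width at most $k$, and $U$ has path-width
$m>w$. So Theorem \ref{lower} also holds for path-width.

For graphs and codes we can remove the dependence on $n$. Jeong, Kim and Oum
\cite{JKO} give an algorithm that finds an ordering of width at most $j$, if
there is one, in time $2^{O(j^{2})}$ times a polynomial. It applies to linear
rank-width, and to matroids represented over a fixed finite field.

\begin{corollary}
Given a graph of linear rank-width $p$, or a generator matrix of a code of
trellis-width $p$ over a fixed finite field, one can find an ordering of width
$O(p^{3})$ in deterministic polynomial time.
\end{corollary}

\begin{proof}
Run the algorithm of \cite{JKO} for $j=0,1,\ldots,\lfloor\sqrt{\log n}\rfloor$.
This takes polynomial time, and the first success gives an optimal ordering.
If there is no success then $\log n<p^{2}$, and Corollary \ref{path} applies.
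\end{proof}

\subsection{Clique-width}

The \emph{clique-width} of a simple graph is the least number of labels needed
to build it from labeled vertices by taking disjoint unions, renaming labels,
and adding all edges between the vertices of two different labels \cite{CO}.
Rank-width is at most clique-width, but clique-width is bounded only by an
exponential function of rank-width \cite{OS}. Theorem \ref{graphs} therefore
does not give a polynomial approximation of clique-width in general. It does
give one for graphs whose neighborhoods have bounded VC-dimension. Recall that
this dimension is the largest size of a set $Z$ of vertices such that every
subset of $Z$ has the form $N(v)\cap Z$.

\begin{corollary}
Given a simple graph of clique-width $c$ whose neighborhoods have VC-dimension
at most $D$, one can find in polynomial time a construction of the graph that
uses at most $2(10c^{2}+1)^{D}$ labels.
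\end{corollary}

\begin{proof}
Theorem \ref{graphs} provides a sequence of splits in which every part $X$ has
$\rho_{G}(X)\leq10c^{2}$. Classify the vertices of $X$ by their neighborhoods
outside $X$. The class of a vertex is determined by its entries in a column
basis of the matrix that defines $\rho_{G}(X)$. By Sauer's lemma \cite{Sa}, a
set system of VC-dimension at most $D$ has at most $(z+1)^{D}$ traces on a set
of size $z$. Hence there are at most $C=(10c^{2}+1)^{D}$ classes.

As in \cite{OS}, build each part with one label for each class. For a split of
$X$ into $X_{1}$ and $X_{2}$, permute the $2C$ labels so that the finished
parts $X_{1}$ and $X_{2}$ use disjoint sets of labels. A class of $X_{1}$ and
a class of $X_{2}$ are joined by all possible edges or by none, so the edges
between the parts can be added. Each class of $X$ is a union of these classes,
so renaming completes the step.
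\end{proof}

\end{document}
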